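\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,tikz-cd,hyperref}
\numberwithin{equation}{section}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Aa}{\mathfrak{A}}
\newcommand{\Mm}{\mathbf{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
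\newtheorem{setup}[thm]{Set-up}

\begin{document}

\title{Sarkisov program for foliations of arbitrary dimension and rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two Mori fiber spaces produced by the minimal model program of an lc foliation on a $\Qq$-factorial klt variety are connected by Sarkisov links. Nothing is assumed about the dimension, the rank, or the algebraicity of the leaves. Every Mori fiber space in the chain is again an output of the minimal model program of the given foliation, so the foliation stays lc throughout. The same holds for adjoint foliated structures over a base, and for $\Qq$-factorial lc pairs whose underlying variety need not be klt.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The ground field is $\mathbb C$.

\medskip

\noindent\textbf{Sarkisov program for pairs.} The minimal model program (MMP) involves choices, and different choices may lead to different Mori fiber spaces. The Sarkisov program seeks to factor the birational map between two of them into elementary maps, the Sarkisov links (Definition \ref{defn: link}). This was achieved by Corti \cite{Cor95} for terminal threefolds, by Hacon and M\textsuperscript{c}Kernan \cite{HM13} for klt pairs, and by Liu \cite{Liu21} for klt generalized pairs. For lc pairs, Miyamoto treated surfaces and toric varieties \cite{Miy19,Miy22}.

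\medskip

\noindent\textbf{Foliated Sarkisov program.} Mascharak \cite{Mas24} obtained the factorization for F-dlt foliations of co-rank one on threefolds. Chen, Liu, and Wang \cite[Theorem 1.3]{CLW26} obtained it in every dimension for lc \emph{algebraically integrable} adjoint foliated structures on $\Qq$-factorial klt varieties, and deduced the case of rank one foliations on threefolds. Their argument needs algebraic integrability twice: for the MMP of \cite{CHLMSSX25}, and for the existence of foliated log resolutions. The MMP for adjoint structures has since been extended to co-rank one on threefolds \cite{MV26}. Resolution of singularities for arbitrary foliations remains open.

We remove the integrability hypothesis in all dimensions.

\begin{thm}\label{thm: main foliation}
Let $\Ff$ be an lc foliation on a $\Qq$-factorial klt projective variety $W$. Any two Mori fiber spaces obtained from $W$ by $K_\Ff$-MMPs are connected by finitely many Sarkisov links, in such a way that every Mori fiber space in the chain is obtained from $W$ by a $K_\Ff$-MMP.
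\end{thm}

This is a special case of the following result. The terminology is recalled in Section \ref{sec: prelim}.

\begin{thm}\label{thm: main}
Let $\Aa_W/U$ be an lc adjoint foliated structure whose ambient variety $W$ is $\Qq$-factorial. Assume that
\begin{enumerate}
\item[(a)] $W$ is klt, or
\item[(b)] $\Aa_W$ is a pair.
\end{enumerate}
Let $W\dashrightarrow X$ and $W\dashrightarrow X'$ be $K_{\Aa_W}$-MMPs$/U$ ending with Mori fiber spaces $f\colon X\to Z$ and $f'\colon X'\to Z'$. Then the induced map $X\dashrightarrow X'$ is a composition of Sarkisov links$/U$ between Mori fiber spaces $f=f_0,f_1,\dots,f_m=f'$, such that:
\begin{enumerate}
\item each $f_i$ is the output of a $K_{\Aa_W}$-MMP$/U$;
\item in each link, all varieties in the sequence of flips are obtained from $W$ by finitely many steps of a $K_{\Aa_W}$-MMP$/U$.
\end{enumerate}
In particular, the structure induced on each of these varieties is lc, and in case {\rm(a)} each of them is klt.
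\end{thm}

Conclusions (1) and (2) strengthen \cite{CLW26} even for algebraically integrable foliations. There the structure is perturbed and $W$ is replaced by a higher model, so the intermediate spaces are Mori fiber spaces of an auxiliary structure, and the original structure is not asserted to be lc on them. In Theorem \ref{thm: main}, any property of $\Aa_W$ that is preserved by the MMP holds along the whole chain. Case (b) is the Sarkisov program for $\Qq$-factorial lc pairs in every dimension.

We do not treat foliations on non-klt varieties. We also do not claim that any two birational foliated Mori fiber spaces come from a common lc model.

The proof has two parts, one for each use of integrability in \cite{CLW26}. The first (Section \ref{sec: fg}) supplies the finite generation of the adjoint rings that we need. As in \cite{CLW26}, we move $K_\Ff$ slightly towards $K_X$. We then show that the section ring of a big divisor $K_\Aa+(\text{ample})$ is, up to truncation, the canonical ring of a klt pair, so that \cite{BCHM10} applies. This rests on an inequality of discrepancies (Proposition \ref{prop: key}), proved by applying the Bochner formula to the multivector field defining $\Ff$. We borrow the smoothing of divisors from Enoki and Guenancia \cite{Eno88,Gue16}, the use of an auxiliary Monge--Amp\`ere equation from Guo, Phong, and Tong \cite{GPT23}, and the special Fujita approximations conjectured by Li \cite{Li21} and constructed by Trusiani \cite{Tru26}.

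The second part (Section \ref{sec: sarkisov}) avoids a common resolution of $X$ and $X'$. On a fixed model, the outputs of the MMPs with scaling of general ample classes are connected by links. Here we follow the method of \cite{HM13}, with the geography of models derived from finite generation as in \cite{KKL16}. We then observe that two consecutive models of an arbitrary MMP have such an output in common. So one can walk back from $X$ to $W$ one step at a time, and then forward to $X'$.

\section{Preliminaries}\label{sec: prelim}

We use the standard language of \cite{KM98,BCHM10}. Varieties are normal and quasi-projective, and $X\to U$ is always projective. For $\Qq$-Cartier $\Qq$-divisors $D_1,\dots,D_k$, we write $R(X/U;D_1,\dots,D_k)$ for the multigraded section algebra over $U$ of $mD_1,\dots,mD_k$, where $m$ is sufficiently divisible. Its finite generation does not depend on $m$.

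\subsection{Adjoint foliated structures}

A \emph{foliation} $\Ff$ on $X$ is a saturated subsheaf of $T_X$ closed under the Lie bracket, and $\mathcal O_X(-K_\Ff)=\det\Ff$. For a prime divisor $E$ over $X$, we put $\epsilon_\Ff(E)=0$ if $E$ is invariant under the induced foliation, and $\epsilon_\Ff(E)=1$ otherwise.

\begin{defn}[cf. \cite{CHLMSSX25,CLW26}]
An \emph{adjoint foliated structure} $\Aa/U=(X,\Ff,B,\Mm,t)/U$ consists of a foliation $\Ff$ on $X$, an $\Rr$-divisor $B\ge0$, a nef$/U$ b-divisor $\Mm$, and $t\in[0,1]$, such that
$$K_\Aa:=tK_\Ff+(1-t)K_X+B+\Mm_X$$
is $\Rr$-Cartier. It is a \emph{pair} if $\Mm=0$ and either $t=0$ or $\Ff=T_X$. For a projective birational morphism $h\colon Y\to X$, let $\Ff_Y$ be the induced foliation and write
$$h^*K_\Aa=tK_{\Ff_Y}+(1-t)K_Y+B_Y+\Mm_Y.$$
The \emph{log discrepancy} of a prime divisor $E\subset Y$ is
$$A_\Aa(E):=t\epsilon_\Ff(E)+1-t-\mult_EB_Y,$$
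and $\Aa$ is \emph{lc} if $A_\Aa\ge0$. We call $\Aa/U$ \emph{admissible} if it is lc, $X$ is $\Qq$-factorial, and either $X$ is klt or $\Aa$ is a pair.
\end{defn}

When $B=0$ and $\Mm=0$, we write $A_X$ and $A_\Ff$ for the log discrepancies with $t=0$ and $t=1$. If $Y$ is smooth and $\Mm$ descends to $Y$, then for all $E$ over $Y$,
\begin{equation}\label{eq: discrepancy}
A_\Aa(E)=tA_{\Ff_Y}(E)+(1-t)A_Y(E)-\ord_EB_Y.
\end{equation}

\begin{lem}\label{lem: log order}
Let $\Ff$ be a foliation of rank $r$ on a smooth variety $X$. Let $E$ be a prime divisor on a smooth birational model $X'\to X$, with local equation $z$. Let $\xi$ generate $\det\Ff\subset\bigwedge^rT_X$ near the generic point of the center of $E$. Then, at the generic point of $E$, $z^{A_\Ff(E)}\xi$ is a non-vanishing section of $\bigwedge^rT_{X'}(-\log E)$. Consequently
$$A_\Ff(E)=\max\bigl\{-\ord_E\langle\xi,d\log f_1\wedge\dots\wedge d\log f_r\rangle\ \big|\ f_i\in\mathbb C(X)^*\bigr\}.$$
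\end{lem}
\begin{proof}
We work at the generic point of $E$. By definition, $z^{A_\Ff(E)-\epsilon_\Ff(E)}\xi$ generates $\det\Ff_{X'}$. The sheaf $\Ff_{X'}\cap T_{X'}(-\log E)$ is saturated in $T_{X'}(-\log E)$, and has colength $\epsilon_\Ff(E)$ in $\Ff_{X'}$. This gives the first claim. The second follows because the forms $d\log f$ lie in and generate $\Omega^1_{X'}(\log E)$.
\end{proof}

\subsection{Steps of the MMP and ample models}

Let $D$ be an $\Rr$-Cartier $\Rr$-divisor on $X$, and let $g\colon X\to T$ be a contraction$/U$ with $\rho(X/T)=1$ and $-D$ ample$/T$. If $\dim T<\dim X$, then $g$ is a \emph{$D$-Mori fiber space}. Otherwise, for $\Qq$-factorial $X$, the corresponding \emph{step of the $D$-MMP$/U$} is $g$ if $g$ is divisorial, and the $D$-flip of $g$ if $g$ is small.

A birational map $\phi\colon X\dashrightarrow Y$ over $U$ is the \emph{ample model} of $D$ if it extracts no divisor, $\phi_*D$ is ample$/U$, and $p^*D=q^*\phi_*D+N$ with $N\ge0$ on a common resolution $X\xleftarrow{p}\widetilde X\xrightarrow{q}Y$. The divisor $N$ is $q$-exceptional. By the negativity lemma, if two numerically equivalent divisors have ample models, then they have the same $N$, and hence the same ample model. If $Y$ is $\Qq$-factorial, the same lemma shows that $\phi_*$ preserves numerical equivalence over $U$ and that $\phi$ is the ample model of every divisor in the class of $D$.

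The next statement is \cite[Theorem 4.1 and Proposition 4.7]{ELMNP06}, applied to the relative base ideals; see also \cite{KKL16}.

\begin{thm}\label{thm: fan}
Assume that $R(X/U;D_1,\dots,D_k)$ is finitely generated. Let $\mathcal E$ be the cone generated by the $\Qq$-divisors in $\sum\Rr_{\ge0}D_i$ that are $\Qq$-linearly equivalent over $U$ to effective divisors. Then $\mathcal E$ is the support of a finite rational fan $\Sigma$, and there are a resolution $h\colon\widetilde X\to X$ and decompositions
$$h^*D=P(D)+N(D),\qquad D\in\mathcal E,$$
which are linear on each cone of $\Sigma$, with $P(D)$ semi-ample$/U$. For rational $D$ and sufficiently divisible $m$, $mN(D)$ is the fixed part of $|mh^*D/U|$.
\end{thm}

\subsection{Approximation of big divisors}

In this subsection $U$ is affine. For a big$/U$ $\Qq$-Cartier $\Qq$-divisor $D$, put
$$|D|_\Qq:=\{\Delta\ge0\mid\Delta\sim_\Qq D\},\qquad\sigma_E(D):=\inf\{\ord_E\Delta\mid\Delta\in|D|_\Qq\}.$$
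The function $\sigma_E$ is homogeneous and subadditive. If $X$ is smooth and $F\ge0$, then the positivity of the lc threshold gives a constant $C_F$ such that
\begin{equation}\label{eq: lct}
\ord_EF\le C_FA_X(E)\quad\text{for all }E.
\end{equation}

\begin{lem}\label{lem: uniform}
Let $X$ be smooth, $D$ a big$/U$ $\Qq$-divisor, and $\eta>0$. There is $\Delta\in|D|_\Qq$ such that $\ord_E\Delta\le\sigma_E(D)+\eta A_X(E)$ for all $E$.
\end{lem}
\begin{proof}
We may assume that $D$ is Cartier. Let $\mathfrak b_m$ be the base ideal of $|mD|$ and $\mathcal J_m:=\mathcal J(\|mD\|)$. By \cite[\S11.2]{Laz04}, we have $\mathfrak b_{km}\subset\mathcal J_m^k$, and there is a divisor $G$ such that $\mathcal O_X(mD+G)\otimes\mathcal J_m$ is globally generated for all $m$. Write $m_0D\sim G+F$ with $F\ge0$. Then
$$\ord_E\mathfrak b_{m+m_0}\le\ord_E\mathcal J_m+\ord_EF\le m\sigma_E(D)+C_FA_X(E).$$
The moving part of a general $M\in|(m+m_0)D|$ is smooth on a log resolution of $\mathfrak b_{m+m_0}$. Hence $\ord_EM\le\ord_E\mathfrak b_{m+m_0}+A_X(E)$ for all $E$. Take $\Delta=M/(m+m_0)$ with $m\gg0$.
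\end{proof}

The following is a version of Trusiani's theorem \cite{Tru26}. We include a proof, since we also need the bound $N\le\pi^*\Delta$.

\begin{lem}\label{lem: fujita}
Let $X$ be smooth and projective of dimension $n$, and let $D$ and $\Delta\ge0$ be $\Qq$-divisors with $D-\Delta$ ample. For every $\eta>0$ there are a log resolution $\pi\colon Y\to X$ of $\Delta$, which is an isomorphism outside $\Supp\Delta$, and a decomposition $\pi^*D=P+N$ into $\Qq$-divisors, such that
$$P\text{ is ample},\qquad0\le N\le\pi^*\Delta,\qquad P^{n-1}\cdot(N+K_{Y/X})<\eta.$$
\end{lem}
\begin{proof}
We omit pullbacks from the notation. Choose a rational $\epsilon_0\in(0,1)$ such that $D-\Delta_0$ is ample, where $\Delta_0:=(1-\epsilon_0)\Delta$. Choose an ample $G$ with $G-K_X$ ample, and let $\tau>0$ be small and rational.

Resolve the base ideal of a large multiple of $D-\tau G$. By Fujita's theorem \cite[\S11.4]{Laz04}, we get $Y_0\to X$, an isomorphism outside $\Supp\Delta$, and $D-\tau G=P_0+N_0$ with $P_0$ semi-ample, $0\le N_0\le\Delta_0$, and $P_0^n\ge\vol(D-\tau G)-\tau^2$. Put $Q:=P_0+\tau G$. Siu's inequality $\vol(P_0-\tau G)\ge P_0^n-n\tau P_0^{n-1}\cdot G$ gives
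\begin{align*}
Q^n\ge P_0^n+n\tau P_0^{n-1}\cdot G&\ge2\vol(D-\tau G)-\vol(D-2\tau G)-2\tau^2\\
&=\vol(D)-o(\tau),
\end{align*}
because the volume is differentiable on the big cone \cite[Theorem A]{BFJ09}.

The big divisor
$$L:=Q+\tau K_{Y_0/X}=\tau\bigl(K_{Y_0}+(G-K_X)+P_0/\tau\bigr)$$
is $\Qq$-linearly equivalent to a multiple of the log canonical divisor of a klt pair. So it has an ample model by \cite{BCHM10}. Its stable base locus lies in $\Supp K_{Y_0/X}$. Hence there is $Y\to Y_0$ such that $\pi\colon Y\to X$ is as in the statement and $L=P+N'$, where $P$ is pulled back from the ample model and $N'$ is the asymptotic fixed part. Both $N'$ and $K_{Y/Y_0}$ are exceptional over the ample model, so their intersections with $P^{n-1}$ vanish.

As $Q$ is semi-ample, $N'\le\tau K_{Y_0/X}$. Thus $P-Q$ is effective and $\pi$-exceptional, and $N:=D-P\le N_0$. The negativity lemma gives $N\ge0$. Therefore $Q^n\le P^n\le\vol(D)$, and
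$$\tau P^{n-1}\cdot K_{Y/X}=P^n-P^{n-1}\cdot Q\le\vol(D)-Q^n=o(\tau).$$

Choose an exceptional $\Qq$-divisor $0\le F\le\epsilon_0\pi^*\Delta$ such that $D-\Delta_0-F$ is ample on $Y$. Replace $N$ by $(1-\epsilon)N+\epsilon(\Delta_0+F)$ for a tiny rational $\epsilon>0$. Now $P=D-N$ is ample and $N\le\pi^*\Delta$, and still $P^{n-1}\cdot K_{Y/X}\to0$ and $P^n\to\vol(D)$ as $\tau\to0$. Finally, \cite[Theorem 4.1]{BDPP13} gives $(P^{n-1}\cdot N)^2\le C(\vol(D)-P^n)$, with $C$ depending only on $X$ and $D$.
\end{proof}

\subsection{Monge--Amp\`ere equations}

We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and write possibly singular metrics on $\Qq$-line bundles additively, as \emph{weights}. An effective $\Qq$-divisor $Z$ defines the plurisubharmonic (psh) weight $\phi_Z:=\log|s_Z|^2$. If $\phi$ is a weight on the canonical bundle, then $e^\phi$ is a measure with Ricci form $-dd^c\phi$.

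\begin{thm}[{\cite{Yau78}, \cite[Theorem A]{GL21}}]\label{thm: MA}
Let $(Y,\theta_0)$ be a compact K\"ahler manifold of dimension $n$, and $\mu$ a smooth positive volume form of mass $1$. Assume that $\int_Y(-\psi)^{n+1}d\mu\le M$ for every $\theta_0$-psh function $\psi$ with $\sup\psi=0$. Then there is a K\"ahler form $\theta=\theta_0+dd^c\psi$ with $\theta^n=(\int_Y\theta_0^n)\mu$ and $\sup\psi=0$, and $|\psi|$ is bounded by a constant depending only on $n$ and $M$.
\end{thm}

\section{Finite generation}\label{sec: fg}

\subsection{An inequality of discrepancies}

The next proposition assumes nothing about the singularities of $\Ff$. Informally, it compares the discrepancies of the foliation and of the variety on the ample model of $D$, before that model is known to exist.

\begin{prop}\label{prop: key}
Let $X$ be smooth and projective over an affine variety $U$. Let $\Aa=(X,\Ff,B,0,t)$ with $B$ and $t$ rational, and let $H$ be a semi-ample $\Qq$-divisor such that $D:=K_\Aa+H$ is big$/U$. Let $c\in\Qq_{>0}$ and $\Gamma\in|K_X+cD|_\Qq$. Assume that $(X,c\Delta-\Gamma)$ is sub-klt for some $\Delta\in|D|_\Qq$. Then for every prime divisor $E$ over $X$,
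$$A_X(E)+\ord_E\Gamma-c\,\sigma_E(D)\ \ge\ A_\Aa(E)+\sigma_E(D).$$
\end{prop}

\begin{proof}
Let $n:=\dim X$ and $r:=\operatorname{rank}\Ff$.

\medskip

\noindent\textbf{Step 1.} We reduce to the projective case.

Embed $U$ in an affine space, and let $\bar U$ be its projective closure. Choose a smooth projective compactification $\bar X\to\bar U$ of $X$ on which $H$ extends to a semi-ample divisor. The pullback $\Lambda$ of the hyperplane at infinity is base point free and has support $\bar X\setminus X$. Extend $\Ff$ and $B$ to $\bar X$, and add a large multiple of $\Lambda$ to the extension of $H$. The resulting extension $\bar D$ of $D$ is big, and $\Delta$ and $\Gamma$ extend to $\bar\Delta\in|\bar D|_\Qq$ and $\bar\Gamma\in|K_{\bar X}+c\bar D|_\Qq$.

For $k\gg0$ and general $\Lambda'\in|k\Lambda|_\Qq$, the sub-pair $(\bar X,c(\bar\Delta+\Lambda')-(\bar\Gamma+ck\Lambda))$ is sub-klt. So $\bar D+k\Lambda$ and $\bar\Gamma+ck\Lambda$ satisfy the hypotheses. Since $\sigma_E(\bar D+k\Lambda)\ge\sigma_E(D)$, we may assume that $U$ is a point.

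Choose $\Delta_1\ge0$ with $D-\Delta_1$ ample, and replace $\Delta$ by $(1-\epsilon)\Delta+\epsilon\Delta_1$ for a small rational $\epsilon>0$. From now on $D-\Delta$ is ample instead of trivial, and $(X,c\Delta-\Gamma)$ is still sub-klt.

\medskip

\noindent\textbf{Step 2.} We choose models and reference metrics.

For $j\ge1$, let $\pi\colon Y\to X$ and $\pi^*D=P+N$ be given by Lemma \ref{lem: fujita} with $\eta=1/j$. We usually suppress the index $j$. The letter $C$ denotes positive constants independent of $j$. Note that $(D-\Delta)^n\le P^n\le\vol(D)$. We regard $X^\circ:=X\setminus\Supp(\Delta+\Gamma+B)$ as an open subset of every $Y$. Fix a K\"ahler form $\omega$ on $X$, a smooth weight $\rho$ on $D$, and smooth psh weights $\rho_H$ on $H$ and $\rho'$ on $D-\Delta$, with $\rho'+\phi_\Delta\le\rho$.

Let $p_*$ be the largest psh weight on $P$ with $p_*+\phi_N\le\rho$. It is bounded because $P$ is ample, and $p_*\ge\rho'+\phi_{\pi^*\Delta-N}$. It is a decreasing limit of smooth strictly psh weights \cite{BK07}. By Dini's theorem, one of these weights $p\ge p_*$ satisfies $p+\phi_N\le\rho+1$. Put $\theta_0:=dd^cp$. Then $\varphi:=p+\phi_N$ descends to a psh weight on $D$, and
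\begin{equation}\label{eq: phi}
\rho'+\phi_\Delta\le\varphi\le\rho+1.
\end{equation}
Thus $\mu^0:=e^{\phi_\Gamma-c\varphi}$ lies between two measures independent of $j$:
$$\mu_-:=e^{\phi_\Gamma-c\rho-c}\ \le\ \mu^0\ \le\ \mu_+:=e^{\phi_\Gamma-c\phi_\Delta-c\rho'}.$$
By the sub-klt hypothesis, $\mu_+$ has density in $L^q(X)$ for some $q>1$. We claim that
\begin{equation}\label{eq: moment}
\int_Y(-\psi)^{n+1}d\mu^0\le C\quad\text{for all $\theta_0$-psh $\psi$ with }\sup\psi=0.
\end{equation}
Indeed, $\psi_X:=\varphi+\psi-\rho$ is a $dd^c\rho$-psh function on $X$. Let $s:=\sup\psi_X$. Then $p+\psi-s\le p_*\le p$, so $s\ge0$. By \eqref{eq: phi}, $-\psi\le1+s-\psi_X$. Sup-normalized $dd^c\rho$-psh functions are bounded in $L^m(X)$ for every finite $m$, so H\"older's inequality gives \eqref{eq: moment}.

\medskip

\noindent\textbf{Step 3.} We smooth $\mu^0$ and solve a Monge--Amp\`ere equation.

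Fix $j$. For each component $F$ of $N+\pi^*\Gamma+K_{Y/X}$, choose a smooth weight $\rho_F\ge\phi_F$ on $F$. For $\epsilon>0$ put $\phi_F^\epsilon:=\log(e^{\phi_F}+\epsilon e^{\rho_F})$, and extend this notation linearly. By convexity,
$$dd^c\phi_F^\epsilon\ge\frac{\epsilon}{e^{\phi_F-\rho_F}+\epsilon}\,dd^c\rho_F.$$
Let $\gamma_\epsilon$ be a large multiple, independent of $\epsilon$, of the sum of these fractions. Then
$$\beta_Z:=dd^c\phi_Z^\epsilon+\gamma_\epsilon\theta_0\ge0\quad\text{for }Z=N,\ N+K_{Y/X},\ \pi^*\Gamma+K_{Y/X},$$
and $0\le\gamma_\epsilon\le o(1)\sum_F(1+\rho_F-\phi_F)$ uniformly on $Y$ as $\epsilon\to0$.

Consider the smooth positive volume form
$$\mu:=\exp\bigl(\phi^\epsilon_{\pi^*\Gamma+K_{Y/X}}-c\phi_N^\epsilon-cp\bigr)$$
on $Y$. Since $N\le\pi^*\Delta$, the negative part of $\pi^*\Gamma+K_{Y/X}-cN$ has simple normal crossing support and coefficients greater than $-1$. By dominated convergence, $\mu\to\mu^0$ in $L^{q'}(Y)$ as $\epsilon\to0$, for some $q'>1$ depending on $j$. So \eqref{eq: moment} holds for $\mu$, with $C+1$ in place of $C$, once $\epsilon$ is small. Theorem \ref{thm: MA} gives a K\"ahler form
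$$\theta=\theta_0+dd^c\psi,\qquad\theta^n=\frac{P^n}{\mu(Y)}\,\mu,\qquad|\psi|\le C,$$
and $C^{-1}\le P^n/\mu(Y)\le C$. By the Chern--Levine--Nirenberg inequality, the integrals $\int_Y(\rho_F-\phi_F)\,\theta_0\wedge\theta^{n-1}$ are bounded independently of $\epsilon$. Hence $\int_Y\gamma_\epsilon\theta_0\wedge\theta^{n-1}\to0$ as $\epsilon\to0$.

We now fix $\epsilon=\epsilon_j$ so small that the following all tend to $0$ as $j\to\infty$: this last integral, the total variation of $\mu-\mu^0$, and, locally uniformly on $X^\circ$, the three functions $\phi_Z^\epsilon-\phi_Z$.

\medskip

\noindent\textbf{Step 4.} We apply the Bochner formula.

The foliation defines a non-zero section $\xi$ of
$$\textstyle\bigwedge^rT_X\otimes\mathcal O_X(K_\Ff)=\Omega_X^{n-r}\otimes\mathcal O_X(K_\Ff-K_X).$$
Its pullback as a twisted form is a holomorphic section $\xi_Y$ of $\bigwedge^rT_Y\otimes\mathcal O_Y(\pi^*K_\Ff+K_{Y/X})$. Thus $\log|\xi_Y|_\theta^2$ is a weight on $\pi^*K_\Ff+K_{Y/X}$, equal to $\log|\xi|_\theta^2+\phi_{K_{Y/X}}$ on $X^\circ$. Put $\square:=\tr_\theta dd^c$. We have
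$$\Ric\theta\le\beta:=c\theta_0+c\beta_N+\gamma_\epsilon\theta_0,\qquad\beta\ge0.$$
The mean curvature of $\bigwedge^rT_Y$ is the Ricci endomorphism acting as a derivation. Its eigenvalues are sums of $r$ of the $n$ Ricci eigenvalues, so they are at most $\tr_\theta\beta$. The Bochner inequality therefore gives
$$\square\log|\xi_Y|^2_\theta\ge-\tr_\theta\beta\quad\text{where }\xi_Y\ne0.$$
Also $\square\log\mu=-\tr_\theta\Ric\theta\ge-\tr_\theta\beta$.

Since $\pi^*(K_\Aa+H)=P+N$, the expression
$$u:=t\log|\xi_Y|_\theta^2+(1-t)\log\mu+\phi_B+\rho_H-\phi^\epsilon_{N+K_{Y/X}}-p-(c+1)\psi$$
is a continuous function $Y\to[-\infty,\infty)$, smooth where it is finite. Using $\square\psi=n-\tr_\theta\theta_0$, we find on that locus
\begin{equation}\label{eq: laplace}
\square u\ge-(c+1)n-g,\qquad g:=\tr_\theta(c\beta_N+\beta_{N+K_{Y/X}}+\gamma_\epsilon\theta_0)\ge0.
\end{equation}
By Lemma \ref{lem: fujita} and Step 3,
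\begin{equation}\label{eq: flux}
\int_Yg\,\theta^n=nP^{n-1}\cdot\bigl((c+1)N+K_{Y/X}\bigr)+o(1)\longrightarrow0\quad(j\to\infty).
\end{equation}
Locally uniformly on $X^\circ$, we have $u=v-(c+1)\psi+o(1)$, where
$$v:=t\log|\xi|_\theta^2+(1-t)(\phi_\Gamma-c\varphi)+\phi_B+\rho_H-\varphi.$$

\medskip

\noindent\textbf{Step 5.} We find a constant $C_0$ such that, for every compact $S\subset X^\circ$, the $\omega^n$-measure of $S\cap\{v>C_0\}$ tends to $0$ as $j\to\infty$.

Since $N\ge0$,
\begin{equation}\label{eq: trace}
\int_{X^\circ}(\tr_\omega\theta)\,\omega^n\le nD\cdot[\omega]^{n-1}.
\end{equation}
Put $M:=2(c+2)^n$. Fix a compact $S_0\subset X^\circ$ with $\mu_+(X\setminus S_0)<\mu_-(X)/(3M)$. On $S_0$ we have $\mu\le C\omega^n$ and $u\le C+C\log(1+\tr_\omega\theta)$. By \eqref{eq: trace} and Chebyshev's inequality, there is a constant $b$ such that, for $j\gg0$, $\mu(\{u>b\})\le\mu(Y)/M$, and $u\le b$ on at least half of $S_0$ with respect to $\omega^n$.

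Choose a smooth function $1\le f\le M$ on $Y$ that equals $1$ on $\{u\le b\}$ and $M$ on $\{u\ge b+1\}$. Then $\int f\,d\mu\le2\mu(Y)$. Theorem \ref{thm: MA}, applied to the normalization of $f\mu$, gives a K\"ahler form $\theta_0+dd^c\psi'$ with
$$(\theta_0+dd^c\psi')^n\ge\tfrac12f\,\theta^n,\qquad|\psi'|\le C.$$
The inequality of arithmetic and geometric means gives $\square(\psi'-\psi)\ge(c+1)n$ on $\{u\ge b+1\}$. Put $w:=u+\psi'-\psi-b'$, with $b'$ independent of $j$ and so large that $w\le u-b-1$. By \eqref{eq: laplace}, $\square w\ge-g$ on $\{w\ge0\}$.

Let $\zeta\colon\Rr\to[0,1]$ be smooth, with $\zeta=0$ on $(-\infty,0]$, $\zeta=1$ on $[2,\infty)$, and $0\le\zeta'\le1$. Define $\chi$ by $\chi''=(\zeta')^2$ and $\chi=0$ on $(-\infty,0]$. Then $0\le\chi'\le1$, and $\chi(w)$ and $\zeta(w)$ are smooth on $Y$. From $\int_Y\square\chi(w)\,\theta^n=0$ and \eqref{eq: flux} we obtain
$$\int_Y|d\zeta(w)|_\theta^2\,\theta^n\le C\int_Yg\,\theta^n\longrightarrow0.$$
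Let $\Omega\Subset X^\circ$ be any connected, smoothly bounded open set containing $S_0$. On $\Omega$, the ratio $\theta^n/\omega^n$ has a positive lower bound independent of $j$. Moreover $|\cdot|_\omega^2\le(\tr_\omega\theta)|\cdot|_\theta^2$ on $1$-forms. So the Cauchy--Schwarz inequality and \eqref{eq: trace} give
$$\int_\Omega|d\zeta(w)|_\omega\,\omega^n\longrightarrow0.$$
Since $\zeta(w)$ vanishes on half of $S_0$, the Poincar\'e inequality shows that $\zeta(w)\to0$ in $L^1(\Omega)$. Hence the measure of $\Omega\cap\{w\ge2\}$ tends to $0$. For $j\gg0$ we have $v\le w+C$ on $\Omega$, with $C$ independent of $\Omega$. This proves the claim.

\medskip

\noindent\textbf{Step 6.} We evaluate $v$ near $E$.

Put $\sigma:=\sigma_E(D)$ and $a:=A_X(E)+\ord_E\Gamma-c\sigma$. On a smooth model containing $E$, take a small coordinate polydisc $\{|z_k|\le1\}$ around a general point of $E=\{z_1=0\}$. We may assume that $\{z_1\ne0\}$ embeds in $X^\circ$ and that all our line bundles on $X$ are trivialized near the image of the polydisc. Put
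$$\ell:=-\log|z_1|^2,\qquad\omega_E:=\frac{i\,dz_1\wedge d\bar z_1}{|z_1|^2}+\sum_{k\ge2}i\,dz_k\wedge d\bar z_k.$$
As $P$ is ample, $\ord_EN\ge\sigma$. So $\varphi+\sigma\ell$ extends to a psh function on the polydisc. The maximum principle in $z_1$ and \eqref{eq: phi} give
\begin{equation}\label{eq: lelong}
-C(\ell+1)\le\varphi\le-\sigma\ell+C.
\end{equation}

For small $\delta>0$, let $S_\delta:=\{\delta\le|z_1|\le2\delta,\ |z_k|\le\frac12\text{ for }k\ge2\}$. Its $\omega_E$-volume does not depend on $\delta$. On $X^\circ$ we have $\theta=dd^c(\varphi+\psi)$. Integrating by parts against a fixed cut-off function of $(z_1/\delta,z_2,\dots,z_n)$, we get
$$\int_{S_\delta}\theta\wedge\omega_E^{n-1}\le C|\log\delta|.$$
Here and below, $C$ is also independent of $\delta$. Thus $\theta\le C\ell\,\omega_E$ on at least half of $S_\delta$. By Steps 3 and 5, for each $\delta$ there are an index $j$ and a point of $S_\delta$ at which
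$$\theta\le C\ell\,\omega_E,\qquad v\le C_0,\qquad\theta^n\ge C^{-1}\mu^0.$$
At this point, \eqref{eq: lelong} gives
$$\phi_\Gamma-c\varphi\ge(A_X(E)-a)\ell-C,\qquad\text{hence}\qquad\log(\theta^n/\omega_E^n)\ge-a\ell-C.$$
The product of any $r$ of the eigenvalues of $\theta$ with respect to $\omega_E$ is at least $(C\ell)^{r-n}\theta^n/\omega_E^n$. By Lemma \ref{lem: log order}, $\log|\xi|_{\omega_E}^2=A_\Ff(E)\ell+O(1)$. Hence
$$\log|\xi|_\theta^2\ge(A_\Ff(E)-a)\ell-C\log\ell.$$
Substituting in the definition of $v$ and using \eqref{eq: discrepancy}, we obtain
$$C_0\ge v\ge(A_\Aa(E)+\sigma-a)\ell-C\log\ell.$$
As $\delta\to0$ we have $\ell\to\infty$, so $a\ge A_\Aa(E)+\sigma$.
\end{proof}

\subsection{Adjoint rings}

\begin{prop}\label{prop: klt ring}
Let $X/U$, $\Aa$, $H$, and $D=K_\Aa+H$ be as in Proposition \ref{prop: key}, with $H$ ample. Assume that there is $\delta>0$ with $A_\Aa(E)+\sigma_E(D)\ge2\delta A_X(E)$ for all $E$. Then, up to truncation, $R(X/U;D)$ is the log canonical ring of a klt pair of general type over $U$.
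\end{prop}
\begin{proof}
Write $D=G+\Delta_1$ with $G$ an ample $\Qq$-divisor and $\Delta_1\ge0$. For a large integer $c$, put $D':=D-\frac1cK_X$, so that $K_X+cD'=cD$. We may assume that $G-\frac1cK_X$ and $H-\frac1cK_X$ are ample. Then $D'$ is big$/U$ and $\sigma_E(D')\le\ord_E\Delta_1$.

Fix $k>0$ and $F\in|K_X+kD|_\Qq$, independently of $c$. From $(1+\frac kc)D\sim_\Qq D'+\frac1cF$ we get $\sigma_E(D)\le\sigma_E(D')+\frac1c\ord_EF$. By \eqref{eq: lct}, we may fix $c$ such that $A_\Aa(E)+\sigma_E(D')\ge\delta A_X(E)$ for all $E$.

For $\Gamma\in|cD|_\Qq$, put
$$a_\Gamma(E):=A_X(E)+\ord_E\Gamma-c\,\sigma_E(D').$$
Suppose that $a_\Gamma\ge\eta A_X$ for some $\eta>0$. Lemma \ref{lem: uniform} gives $\Delta\in|D'|_\Qq$ with $(X,c\Delta-\Gamma)$ sub-klt. Proposition \ref{prop: key}, applied to $D'$, then improves the bound to $a_\Gamma\ge\delta A_X$.

There is $\Gamma_0\in|cD|_\Qq$ with $\Gamma_0\ge c\Delta_1$. It satisfies $a_{\Gamma_0}\ge A_X$, and hence $a_{\Gamma_0}\ge\delta A_X$. Let $\Gamma\in|cD|_\Qq$ be arbitrary. By \eqref{eq: lct}, we can move from $\Gamma_0$ to $\Gamma$ along the segment joining them in finitely many rational steps, each of which lowers $a_\Gamma$ by at most $\frac\delta2A_X$. Improving the bound after each step, we get $a_\Gamma\ge\delta A_X$. Taking the infimum over $\Gamma$ gives
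$$A_X(E)+\sigma_E(cD)-c\,\sigma_E(D')\ge\delta A_X(E).$$
By Lemma \ref{lem: uniform} again, there is $\Delta\in|D'|_\Qq$ with $A_X(E)-c\ord_E\Delta+\sigma_E(cD)>0$ for all $E$.

Let $h\colon Y\to X$ be a log resolution of $\Delta$, and write $K_Y+\Theta=h^*(K_X+c\Delta)\sim_\Qq h^*(cD)$. Then $\mult_E\Theta<1+\sigma_E(cD)$ for all $E\subset Y$. Define a $\Qq$-divisor $\Theta'$ with coefficients in $[0,1)$ as follows: replace the negative coefficients of $\Theta$ by $0$, and lower each coefficient $\ge1$ by at most $\sigma_E(cD)$. The first change adds an effective exceptional divisor, and the second removes part of the fixed divisor. So $(Y,\Theta')$ is klt, and $K_Y+\Theta'$ and $cD$ have the same sections in sufficiently divisible degrees.
\end{proof}

\begin{thm}\label{thm: fg}
Let $\Aa/U$ be admissible with ambient variety $X$, and let $D_1,\dots,D_k$ be $\Qq$-divisors such that each $D_i-K_\Aa$ is ample$/U$. Then $R(X/U;D_1,\dots,D_k)$ is finitely generated. If $X$ is klt and $D_1$ is big$/U$, then $\Proj R(X/U;D_1)$ carries a klt pair, locally over $U$.
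\end{thm}
\begin{proof}
We may assume that $U$ is affine. Write $\Aa=(X,\Ff,B,\Mm,t)$.

\medskip

\noindent\textbf{Step 1.} We treat the case where $k=1$ and $D=D_1$ is big$/U$.

If $\Aa$ is a pair, then $D\sim_\Rr K_X+B+H$ with $H\ge0$ ample and $(X,B+H)$ lc. Such a pair has a good minimal model or a Mori fiber space over $U$ \cite[Theorem 1.5]{HH20}. As $D$ is big$/U$, the former holds, and the ring is finitely generated.

Suppose that $X$ is klt. Let $h\colon Y\to X$ be a log resolution to which $\Mm$ descends. Multiply $B$, $\Mm$, and $t$ by $1-s$, where $s>0$ is small and $(1-s)t\in\Qq$. This replaces $K_\Aa$ by $(1-s)K_\Aa+sK_X$. So $D-K_\Aa$ stays ample, $t$ becomes rational, and $A_\Aa\ge sA_X$. Since $X$ is klt, we have $sA_X\ge3\delta A_Y$ for some $\delta>0$.

Choose an integral exceptional divisor $F\ge0$ with $B_Y+F\ge0$. The divisor $\Mm_Y+h^*(D-K_\Aa)$ is nef and big over $U$. By Kodaira's lemma and \eqref{eq: lct}, it equals $H+F'$, where $H$ is ample, $F'\ge0$, $\ord_EF'\le\delta A_Y(E)$ for all $E$, and $B':=B_Y+F+F'$ is rational. For $\Aa':=(Y,\Ff_Y,B',0,t)$ we have $h^*D+F=K_{\Aa'}+H$. Since $\sigma_E(h^*D+F)\ge\ord_EF$, formula \eqref{eq: discrepancy} gives
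$$A_{\Aa'}(E)+\sigma_E(h^*D+F)\ge A_\Aa(E)-\ord_EF'\ge2\delta A_Y(E).$$
Both assertions now follow from Proposition \ref{prop: klt ring} and \cite[Theorem 1.2]{BCHM10}.

\medskip

\noindent\textbf{Step 2.} We deduce the general case by the projective bundle trick of \cite{BCHM10}.

It is enough to prove finite generation after adding an ample $D_0$ with $D_0-K_\Aa$ ample. Choose $m$ such that all $mD_i$ are Cartier, and consider
$$p\colon\widetilde X:=\mathbb P_X\Bigl(\bigoplus_{i=0}^k\mathcal O_X(mD_i)\Bigr)\to X.$$
Let $L$ be the tautological divisor, $T_i\sim L-p^*(mD_i)$ the coordinate divisors, and $T:=\sum T_i$. Put $\widetilde\Aa:=(\widetilde X,p^{-1}\Ff,p^*B+T,p^*\Mm,t)$. Since $K_{\widetilde X/X}+T\sim0$, we have $K_{\widetilde\Aa}\sim_\Rr p^*K_\Aa$. Hence
$$\tfrac1mL-K_{\widetilde\Aa}\sim_\Rr\tfrac1mT_i+p^*(D_i-K_\Aa)\quad\text{for every }i.$$
This divisor is $p$-ample. As $\bigcap T_i=\emptyset$, it is nef$/U$ even after subtracting the pullback of a small ample divisor. So it is ample$/U$. Moreover $L$ is big$/U$, and $R(\widetilde X/U;L)=R(X/U;D_0,\dots,D_k)$. By Step 1, it remains to check that $\widetilde\Aa$ is lc.

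Base change to a resolution $Y\to X$ to which $\Mm$ descends. Denote the resulting bundle by $\widetilde Y\to Y$ and its foliation by $\widetilde\Ff$. Let $\widetilde E$ be a prime divisor over $\widetilde Y$. The restriction of $\ord_{\widetilde E}$ to $\mathbb C(Y)$ is $e\cdot\ord_E$ for some $E$ over $Y$ and some integer $e\ge0$. Locally $\widetilde Y=Y\times\mathbb A^k$ and $T=\{y_1\cdots y_k=0\}$. If $\xi$ generates $\det\Ff_Y$, then $\xi\wedge\partial_{y_1}\wedge\dots\wedge\partial_{y_k}$ generates $\det\widetilde\Ff$. Apply Lemma \ref{lem: log order} with the functions $f_1,\dots,f_r\in\mathbb C(Y)^*$ and $y_1,\dots,y_k$. It gives
$$A_{\widetilde\Ff}(\widetilde E)\ge eA_{\Ff_Y}(E)+\ord_{\widetilde E}T.$$
The same inequality holds for the full tangent sheaves. By \eqref{eq: discrepancy}, $A_{\widetilde\Aa}(\widetilde E)\ge eA_\Aa(E)\ge0$.
\end{proof}

\begin{lem}\label{lem: step}
Let $\Aa/U$ be admissible with ambient variety $X$. Let $g\colon X\to T$ be a contraction$/U$ with $\rho(X/T)=1$ and $-K_\Aa$ ample$/T$.
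\begin{enumerate}
\item If $L\equiv_T0$, then $L\sim_{\Rr,T}0$.
\item If $g$ is birational, then the corresponding step $X\dashrightarrow X^+$ of the $K_\Aa$-MMP exists, and the induced structure $\Aa^+/U$ is admissible. If $X$ is klt, so is $X^+$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We may assume that $L$ is rational. Let $G$ be ample, and apply Theorems \ref{thm: fg} and \ref{thm: fan} over $T$ to $L$ and $L+G$. We have $N(L+\epsilon G)=0$ for $0<\epsilon\le1$. So $L\in\mathcal E$ and $N(L)=0$. Thus $L$ is semi-ample$/T$, and (1) follows.

(2) Choose a $\Qq$-divisor $D$ such that $-D$ and $D-K_\Aa$ are ample$/T$. By (1), $K_\Aa\sim_{\Rr,T}aD$ with $a>0$. So $X^+=\Proj R(X/T;D)$ exists. It is $\Qq$-factorial by (1) and the usual argument \cite[Propositions 3.36 and 3.37]{KM98}. The negativity lemma gives $A_{\Aa^+}\ge A_\Aa\ge0$. If $X$ is klt, then $X^+$ locally carries a klt pair by Theorem \ref{thm: fg}, so it is klt.
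\end{proof}

\section{Sarkisov program}\label{sec: sarkisov}

\subsection{Notation and set-up}

\begin{defn}\label{defn: link}
A \emph{Sarkisov link$/U$} between $\Qq$-factorial Mori fiber spaces $f_1$ and $f_2$ is a commutative diagram of varieties projective over $U$
\[
\begin{tikzcd}[row sep=1.5em]
V_1\arrow[rr,dashed,"\phi"]\arrow[d,"p_1"']&&V_2\arrow[d,"p_2"]\\
X_1\arrow[d,"f_1"']&&X_2\arrow[d,"f_2"]\\
Z_1\arrow[r,"\alpha_1"']&T&Z_2\arrow[l,"\alpha_2"]
\end{tikzcd}
\]
Here $\phi$ is a possibly empty sequence of flips over $T$, each with respect to some divisor. For each $i$, either $p_i$ is an extremal divisorial contraction and $\alpha_i$ is an isomorphism, or $p_i$ is an isomorphism and $\alpha_i$ is a contraction with $\rho(Z_i/T)=1$. The four combinations are the links of Types I--IV of \cite{HM13,CLW26}.

Let $\Aa/U$ be admissible with ambient variety $X$. We consider birational models together with their maps from $X$, up to isomorphism. A model is \emph{reachable} if it is obtained by finitely many steps of a $K_\Aa$-MMP$/U$. An \emph{output} of $\Aa$ is a Mori fiber space$/U$ for the image of $K_\Aa$ on a reachable model. An \emph{$\Aa$-link} is a Sarkisov link$/U$ between outputs of $\Aa$, compatible with the maps from $X$, in which every variety of the sequence $\phi$ is reachable.
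\end{defn}

\begin{setup}\label{setup}
Let $\Aa/U$ be admissible with ambient variety $X$, and assume that $K_\Aa$ is not pseudo-effective$/U$. Let $\cV$ be the real span of $\Qq$-divisors whose classes form a basis of $N^1(X/U)$. We identify $\cV$ with $N^1(X/U)$, write $\Amp\subset\cV$ for the ample cone, and write $K\in\cV$ for the class of $K_\Aa$. For $H\in\Amp$, put
$$\lambda(H):=\max\{s\mid H+sK\text{ is pseudo-effective}/U\},\qquad e(H):=H+\lambda(H)K.$$
The function $\lambda$ is finite and concave, hence continuous. The class $H+sK$ is big$/U$ for $0\le s<\lambda(H)$.

Let $O$ be a non-empty bounded convex open set with $\overline O\subset\Amp$. The union of the segments $[H,e(H)]$, $H\in\overline O$, is a compact subset of the open convex cone $\mathcal C:=\Amp+\Rr_{\ge0}K$. So it lies in the interior of a cone $\mathcal C_0$ generated by finitely many rational points of $\mathcal C$. Every $\Qq$-divisor with class in $\mathcal C$ has a positive rational multiple $D$ with $D-K_\Aa$ ample$/U$. By Theorem \ref{thm: fg}, we may apply Theorem \ref{thm: fan} to the generators of $\mathcal C_0$. Let $\mathcal E,\Sigma,h,P,N$ be the resulting data. In the interior of $\mathcal C_0$, the cone $\mathcal E$ coincides with the pseudo-effective cone.

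The cones of $\Sigma$ of codimension $0$, $1$, and $2$ in $\cV$ are called \emph{chambers}, \emph{walls}, and \emph{ridges}. For $\cP\in\Sigma$, the divisors $P(D)$ with $D$ in the relative interior $\cP^\circ$ all define the same contraction $q_\cP\colon\widetilde X\to X_\cP$ over $U$. Each face $\cQ$ of $\cP$ gives a contraction $X_\cP\to X_\cQ$. We call $\cP$ \emph{big} if $\dim X_\cP=\dim X$, that is, if the classes in $\cP^\circ$ are big$/U$. Chambers are big, and so are walls that lie in two chambers.
\end{setup}

We keep this set-up until the end of the section.

\begin{lem}\label{lem: models}
Let $\cP\in\Sigma$ be big and let $D\in\cP^\circ$.
\begin{enumerate}
\item $X_\cP$ is the ample model of $D$. If a prime divisor $E\subset X$ is contracted on $X_\cP$, then $X_\cP$ is also the ample model of $D+\epsilon E$ for every $\epsilon>0$.
\item If $\cP$ is a chamber, then $X_\cP$ is $\Qq$-factorial. For each face $\cQ$ of $\cP$, pushforward induces a surjection $\cV/\Span\cQ\to N^1(X_\cP/X_\cQ)$ that sends $\cP^\circ$ to ample classes.
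\end{enumerate}
\end{lem}
\begin{proof}
(1) By linearity, we may take $D$ rational. Let $F$ be a component of $N(D)$ or an $h$-exceptional prime divisor. For sufficiently large and divisible $m$, the divisors $mP(D)+F$ and $mP(D)$ have the same sections locally over $U$. Hence $(q_\cP)_*\mathcal O(F)=\mathcal O$, so $F$ is $q_\cP$-exceptional. Both claims follow.

(2) Since $\cP$ spans $\cV$, every element of $\cV$ has $\Rr$-Cartier pushforward. Any $\Qq$-divisor on $X$ is the sum of an element of $\cV$ and a $\Qq$-divisor $L\equiv_U0$. For rational $D\in\cP^\circ$, the divisor $D+L$ has an ample model, by Theorem \ref{thm: fg} and the argument for (1). This model is $X_\cP$. So the pushforward of $L$ is $\Qq$-Cartier, and $X_\cP$ is $\Qq$-factorial. Thus $\cV\to N^1(X_\cP/U)$ is surjective. Elements of $\cQ$ push forward to classes pulled back from $X_\cQ$, which gives the last claim.
\end{proof}

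\subsection{Construction of the links}

\begin{lem}\label{lem: wall}
Let $\cW$ be a wall between chambers $\cP$ and $\cP'$. Then $X_\cP\dashrightarrow X_{\cP'}$ is one of the following:
\begin{enumerate}
\item an isomorphism;
\item a flip over $X_\cW$;
\item an extremal divisorial contraction onto $X_{\cP'}=X_\cW$, such that the class in $\cV$ of the contracted divisor points across $\cW$ from $\cP$ to $\cP'$;
\item the inverse of a map as in {\rm(3)}, with $\cP$ and $\cP'$ exchanged.
\end{enumerate}
In cases {\rm(2)} and {\rm(3)}, it is a step of the MMP for every class that points across $\cW$ from $\cP$ to $\cP'$.
\end{lem}
\begin{proof}
By Lemma \ref{lem: models}(2), the birational morphisms $X_\cP\to X_\cW\leftarrow X_{\cP'}$ have relative Picard number at most one. A class pointing from $\cP$ to $\cP'$ is anti-ample for the first and ample for the second.

Suppose that the first morphism contracts a divisor, and let $E$ be its strict transform on $X$. By the negativity lemma, $E$ points from $\cP$ to $\cP'$. For $D\in\cW^\circ$ and small $\epsilon>0$, the class of $D+\epsilon E$ lies in $(\cP')^\circ$. So $X_{\cP'}=X_\cW$ by Lemma \ref{lem: models}(1). This is case (3), and the symmetric situation is case (4).

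Otherwise neither morphism contracts a divisor. If one is an isomorphism, then $X_\cW$ is $\Qq$-factorial, so the other is an isomorphism too. If neither is, we are in case (2).
\end{proof}

Call $H\in O$ \emph{general} if it lies neither in the span of a wall nor in $\Span\cQ+\Rr K$ for any $\cQ\in\Sigma$ of codimension at least two. This excludes finitely many proper subspaces.

\begin{lem}\label{lem: scaling}
Let $H\in O$ be general, and let $\cP_0,\dots,\cP_l$ be the chambers met by $[H,e(H)]$, in order. After deleting isomorphisms,
$$X=X_{\cP_0}\dashrightarrow\dots\dashrightarrow X_{\cP_l}$$
is a $K_\Aa$-MMP$/U$. The point $e(H)$ lies in the relative interior of a non-big wall $\cW$ of $\cP_l$, and $\mm(H)\colon X_{\cP_l}\to X_\cW$ is an output of $\Aa$.
\end{lem}
\begin{proof}
The segment meets walls transversally and meets no smaller cone. By Lemma \ref{lem: wall}, for the first claim we only have to exclude case (4).

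Let $E\subset X$ be a prime divisor. The function $\nu(D):=\mult_Eh_*N(D)$ is non-negative, convex, and linear on cones, and $\nu(H)=0$. So it is non-decreasing along the segment. If $E$ survives on $X_{\cP_i}$, then $\nu=0$ on $\cP_i$. If $E$ is contracted on $X_{\cP_i}$, then Lemma \ref{lem: models}(1) shows that $\nu$ has derivative $1$ in the direction of $E$ on $\cP_i^\circ$, so $\nu>0$ there. Hence a contracted divisor never reappears.

Since $e(H)$ is not big$/U$, we have $\dim X_\cW<\dim X$. By Lemma \ref{lem: models}(2), $\rho(X_{\cP_l}/X_\cW)=1$. The class $K$ points out of $\cP_l$ across $\cW$, so its image is anti-ample over $X_\cW$.
\end{proof}

The output $\mm(H)$ does not depend on $\cV$, $O$, or $\Sigma$. Indeed, its total space is the ample model of $H+sK$ for $s$ slightly less than $\lambda(H)$, and it contracts exactly the curves over $U$ on which the image of $e(H)$ is trivial. Let $\cG(X)$ be the set of ample classes that are general for some choice of these data. It is open and dense in $\Amp$, and $\mm$ is locally constant on it.

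\begin{lem}\label{lem: ridge}
Let $\cR$ be a ridge with $e(H)\in\cR^\circ$ for some $H\in O$. Exactly two non-big walls contain $\cR$. Each defines an output of $\Aa$, and these outputs are equal or are connected by an $\Aa$-link.
\end{lem}
\begin{proof}
The point $e(H)$ lies on the boundary of the pseudo-effective cone and in the interior of $\mathcal C_0$. So the cones containing $\cR$ project to a fan in the plane $\cV/\Span\cR$ whose support is a sector of angle at most $\pi$. List its walls and chambers in order as
$$\cW_0,\ \cP_1,\ \cW_1,\ \dots,\ \cP_k,\ \cW_k.$$
The non-big walls among them are $\cW_0$ and $\cW_k$.

The set $O+\Rr_{>0}K$ is an open neighborhood of $e(H)$. Hence each $\cP_i^\circ$ meets $[H',e(H')]$ for some general $H'\in O$. Likewise, each of $\cW_0^\circ$ and $\cW_k^\circ$ contains some $e(H')$, and by the continuity of $e$ we may take $H'$ general. By Lemma \ref{lem: scaling}, every $X_{\cP_i}$ is reachable, and
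$$X_1:=X_{\cP_1}\to Z_1:=X_{\cW_0},\qquad X_2:=X_{\cP_k}\to Z_2:=X_{\cW_k}$$
are outputs. All these varieties map to $T:=X_\cR$. We have $\dim T<\dim X$ and $\rho(X_{\cP_i}/T)\le2$.

Consider the sequence $X_{\cP_1}\dashrightarrow\dots\dashrightarrow X_{\cP_k}$. We claim that a divisorial contraction is followed only by isomorphisms. Suppose that crossing $\cW_i$ gives a divisorial contraction onto $Y$. Then $\rho(Y/T)=1$, so $Y$ has no non-trivial birational contraction over $T$. The next non-trivial crossing, say at $\cW_j$, must therefore extract a divisor $E$, and $E$ points backwards across $\cW_j$. The linear form $\cV/\Span\cR\to N^1(Y/T)=\Rr$ vanishes on $E$. It is positive on $\cW_i^\circ$ and $\cW_j^\circ$, because $X_{\cW_i}=Y=X_{\cW_j}$. So $E$ also points backwards across $\cW_i$. For $D\in\cW_i^\circ$ and small $\epsilon>0$, the class of $D+\epsilon E$ then lies in $\cP_i^\circ$ and has ample model $Y$. This contradicts $X_{\cP_i}\ne Y$ and proves the claim.

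By symmetry, an extraction is preceded only by isomorphisms. So the sequence consists of at most one extraction, then flips, then at most one divisorial contraction.

If there is an extraction, then $\rho(X_1/T)=1$, and $Z_1=T$. If there is none but some crossing is non-trivial, then $X_1$ has a non-trivial birational contraction over $T$. In this case $\rho(X_1/T)=2$ and $\rho(Z_1/T)=1$. The same reasoning applies at the other end, so we have an $\Aa$-link.

Finally, suppose that all crossings are trivial, so that $X_1=X_2$. If $\rho(X_1/T)=2$, we have a link of Type IV with no flips. If $\rho(X_1/T)=1$, the two outputs coincide.
\end{proof}

\begin{prop}\label{prop: connected}
For any $H,H'\in\cG(X)$, the outputs $\mm(H)$ and $\mm(H')$ are connected by finitely many $\Aa$-links.
\end{prop}
\begin{proof}
Choose $O$ containing $H$ and $H'$. If $\cQ\in\Sigma$ has codimension at least three, then $\Span\cQ+\Rr K$ has codimension at least two. Since $\mm$ is locally constant, we may perturb $H$ and $H'$ so that both are general and $[H,H']$ avoids all these subspaces. For each ridge $\cR$, the segment meets $\Span\cR+\Rr K$ at most once.

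Thus the path $e|_{[H,H']}$ stays in the relative interiors of non-big walls, except at finitely many parameters, where it lies in the relative interior of a ridge. A non-big wall lies in a single chamber, so it determines its output. We conclude by applying Lemma \ref{lem: ridge} at each exceptional parameter.
\end{proof}

\subsection{Changing the model}

\begin{prop}\label{prop: overlap}
The following hold.
\begin{enumerate}
\item Let $\phi\colon X\dashrightarrow X^+$ be a step of a $K_\Aa$-MMP$/U$. Then $\mm(H)=\mm(H^+)$ for some $H\in\cG(X)$ and $H^+\in\cG(X^+)$.
\item Let $f\colon X\to Z$ be a $K_\Aa$-Mori fiber space$/U$. Then $f=\mm(H)$ for some $H\in\cG(X)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Lemma \ref{lem: step}, $\Aa^+/U$ is admissible, and $K^+:=\phi_*K$ is not pseudo-effective$/U$. So $\cG(X^+)$ is defined. Let $X\xrightarrow{g}T\xleftarrow{g^+}X^+$ be the contractions of the step, with $g^+=\mathrm{id}$ in the divisorial case. Consider the classes $H$ such that
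\begin{itemize}
\item $H$ is ample$/U$,
\item $H+2K$ is anti-ample$/T$, and
\item $H^+:=\phi_*(H+2K)$ is ample$/U$.
\end{itemize}
They form an open set. It contains $g^*L-K$ for a sufficiently ample $L$ on $T$, since then $H^+=(g^+)^*L+K^+$. The map $H\mapsto H^+$ is affine and surjective, hence open. So we may choose such an $H$ with $H\in\cG(X)$ and $H^+\in\cG(X^+)$.

For $s\ge2$, the class $H+sK$ is anti-ample$/T$, so $\phi$ is a step of the $(H+sK)$-MMP. Hence $H+sK$ is big$/U$ if and only if $H^++(s-2)K^+$ is, and then they have the same ample model. Therefore $\lambda(H)=\lambda(H^+)+2$ and $\phi_*e(H)=e(H^+)$. The description of $\mm$ after Lemma \ref{lem: scaling} gives $\mm(H)=\mm(H^+)$.

(2) By Lemma \ref{lem: step}(1), $N^1(X/U)=f^*N^1(Z/U)\oplus\Rr K$. So the classes $f^*L-sK$, with $L$ ample$/U$ and $s>0$, form an open set. It meets $\Amp$, hence it contains some $H=f^*L-sK\in\cG(X)$. Then $e(H)=f^*L$, and all other points of $[H,e(H)]$ are ample$/U$. Thus $\mm(H)=f$.
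\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $W=W_0\dashrightarrow W_1\dashrightarrow\dots\dashrightarrow W_l=X$ be the steps of the first MMP, and let $\Aa_i$ be the structure induced on $W_i$. By Lemma \ref{lem: step}, each $\Aa_i/U$ is admissible. No $K_{\Aa_i}$ is pseudo-effective$/U$, because the MMP ends with a Mori fiber space. So Section \ref{sec: sarkisov} applies to each $\Aa_i$. A model reachable from $W_i$ is reachable from $W$, so every $\Aa_i$-link is an $\Aa_W$-link.

We show by descending induction on $i$ that $f$ is connected by $\Aa_W$-links to $\mm(H)$ for every $H\in\cG(W_i)$. By Proposition \ref{prop: connected}, it is enough to find one such $H$. For $i=l$ it is given by Proposition \ref{prop: overlap}(2). For $i<l$ it is given by Proposition \ref{prop: overlap}(1) and the induction hypothesis.

The same argument applies to $f'$. So for any $H\in\cG(W)$, both $f$ and $f'$ are connected to $\mm(H)$ by $\Aa_W$-links. The inverse of an $\Aa_W$-link is an $\Aa_W$-link, so we obtain a chain from $f$ to $f'$. All its links are compatible with the maps from $W$, so their composition is the induced map $X\dashrightarrow X'$. Conclusions (1) and (2) hold by the definition of an $\Aa_W$-link. The assertions about singularities follow from Lemma \ref{lem: step}.
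\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main foliation}]
Apply Theorem \ref{thm: main}(a) to $\Aa_W=(W,\Ff,0,0,1)$, with $U$ a point.
\end{proof}

\end{document}
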